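\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\DeclareMathOperator{\E}{E}
\let\P\relax
\DeclareMathOperator{\P}{P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Var}{Var}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\e}{\epsilon}
\newcommand{\ds}{\partial\sigma}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Cohen--Lenstra Statistics of Random Hypertrees via Universal Coding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
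Hypertrees are the two-dimensional analogues of spanning trees. The first homology of a hypertree on $n$ vertices is a finite abelian group, and under Kalai's determinantal measure its order is typically exponential in $n^2$. Kahle and Newman conjectured that its Sylow subgroups follow the Cohen--Lenstra distribution. M\'esz\'aros disproved this at the prime $2$. The conjecture remained open at every odd prime, as did the weaker conjecture that each Sylow subgroup has bounded order in probability. The best known bound on the number of generators was $o(n^2)$.

This paper proves both conjectures. At odd primes the Sylow subgroups converge to independent Cohen--Lenstra groups, and the Sylow $2$-subgroup is tight. The triangles of the hypertree are treated as random linear measurements, and the signals that pass them are counted with a universal code, as in the analysis of minimum entropy pursuit by Jalali and Poor. This count, together with two finer ones, shows that every cocycle is either very small or equidistributed on the triangles around every edge. The limit law then follows by resampling a few triangles.
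\end{abstract}

\section{Introduction}

Take the complete graph on $n$ vertices and fill in a family $T$ of $N=\binom{n-1}{2}$ triangles. If the integral homology group $H_1(T)$ is finite, $T$ is called a \emph{hypertree}. Kalai \cite{Kalai} extended Cayley's formula to these objects:
\[
\sum_T |H_1(T)|^2=n^{\binom{n-2}{2}}.
\]
The \emph{determinantal hypertree} $T_n$ is drawn with probability proportional to $|H_1(T)|^2$. It is the natural analogue of the uniform spanning tree \cite{Lyons}. Unlike a tree, it carries a huge finite group. Which group is it?

The Cohen--Lenstra heuristics \cite{CL} predict that a naturally occurring random abelian $p$-group equals $G$ with probability proportional to $1/|\Aut G|$. Kahle, Lutz, Newman and Parsons \cite{KLNP} observed this law experimentally in random complexes. Let $\Gamma_{n,p}$ be the Sylow $p$-subgroup of $H_1(T_n)$. Kahle and Newman \cite{KN} conjectured that, for every finite abelian $p$-group $G$,
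\begin{equation}\label{eq:conj}
\lim_{n\to\infty}\P(\Gamma_{n,p}\cong G)=\frac{1}{|\Aut G|}\prod_{i\ge1}(1-p^{-i}).
\end{equation}

In \cite{M2}, M\'esz\'aros shows that \eqref{eq:conj} fails for $p=2$. In \cite[Section 1.3]{Mdense} he lists two conjectures as open: that \eqref{eq:conj} holds for odd $p$, and that $\Gamma_{n,p}$ is tight for every $p$. To our knowledge, the strongest upper bound so far is that $\Gamma_{n,p}$ has $o(n^2)$ generators, proved for $p=2$ in \cite{Mmod2} and for all $p$ in \cite{Mdense}. The growth of the order of the whole group is studied in \cite{KN,MP}. The Cohen--Lenstra law is known for matrices with independent entries \cite{Wood}. For $p\ge5$ it is also known for a sparse matrix model that imitates hypertrees \cite{Msparse}. In that model all coordinates are exchangeable, so a vector can be summarized by its histogram. The edges of a complete graph are not exchangeable.

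In this paper we prove \eqref{eq:conj} for every odd $p$, jointly for any finite set of odd primes, and we prove tightness for $p=2$.

Our starting point comes from universal compressed sensing. To show that no wrong signal passes a set of random linear measurements, Jalali and Poor \cite{JP} measure each candidate by its conditional empirical entropy, count the candidates with a universal code, and weigh this count against the probability of passing. A cocycle of $T_n$ is a signal on the edges that passes $N$ random measurements, one per triangle. We show that its probability of passing is at most $e^{-\hat H}$, where $\hat H$ is its code length when each edge is predicted from the paths of length two between its endpoints. Kraft's inequality then cancels the number of signals, and only signals that agree statistically with their own predictions survive.

Several other ideas are borrowed. The cancellation at the scale $e^{o(n^2)}$ was first obtained in \cite{Mdense}, by large deviations for graph limits, and our Theorem \ref{thm:code} is a stability version of it. Separating equidistributed vectors from nearly trivial ones is the strategy of \cite{Huang,Mreg,Msparse}. Counting cocycles of minimal support goes back to \cite{LM}, and our bound on small cycles adapts \cite{ALLM}. Exposing the last few rows is standard for matrices with independent entries \cite{NW}, and the link between cycles and the effect of one more triangle is used in \cite{LP}. The main new steps are a count that is precise enough to control every single edge (Theorem \ref{thm:bal}), the exclusion of nearly trivial cocycles (Theorem \ref{thm:sparse}), and their use in resampling a determinantal measure.

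Section \ref{sec:bg} fixes notation and recalls known facts, and Section \ref{sec:over} outlines the argument. Section \ref{sec:coc} describes the cocycles of $T_n$. Section \ref{sec:tor} states the results on $H_1(T_n)$. The longer proofs are collected in Section \ref{sec:proofs}, and Section \ref{sec:concl} closes with what remains open.

\section{Background}\label{sec:bg}

\subsection{Notation}

Logarithms are natural, and w.h.p.\ means with probability tending to one as $n\to\infty$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. We write $T=T_n$.

Let $E$ be the edge set of the complete graph on $[n]$, with the convention $(b,a)=-(a,b)$. A triangle $\sigma=(a,b,c)$ has boundary $\ds=(a,b)+(b,c)+(c,a)\in\Z^E$. The boundaries span the cycle space $\Zc\subset\R^E$, of dimension $N$. Let $Q$ be the orthogonal projection onto $\Zc$, and define $\nabla:\R^n\to\R^E$ by $(\nabla y)(a,b)=y_b-y_a$. Then
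\begin{equation}\label{eq:lap}
\sum_\sigma \ds\,\ds^{\top}=nQ=nI-\nabla\nabla^\top ,
\end{equation}
where the sum runs over all $\binom n3$ triangles.

Let $G$ be a finite abelian group of order $q$. A \emph{cochain} is a map $z:[n]^2\to G$ with $z(a,a)=0$ and $z(b,a)=-z(a,b)$. It \emph{satisfies} $\sigma=(a,b,c)$ if
\[
z(\ds)\triangleq z(a,b)+z(b,c)+z(c,a)=0,
\]
and \emph{violates} $\sigma$ otherwise. Let $V(z)$ be the number of triangles of $T$ that $z$ violates. Two cochains are in the same \emph{class} if their difference has the form $y(b)-y(a)$. There are $q^N$ classes. For a family $F$ of triangles, the classes that satisfy all of $F$ form the group $H^1(F;G)=\Hom(H_1(F),G)$. An \emph{$\F_p$-cycle} of $F$ is a nontrivial linear relation modulo $p$ among the vectors $\ds$, $\sigma\in F$.

\subsection{Determinantal hypertrees}

The order of $H_1(T)$ is the absolute determinant of $(\ds)_{\sigma\in T}$ in a basis of the integer cycles. Hence the Cauchy--Binet formula and \eqref{eq:lap} give, for all weights $w_\sigma\ge0$,
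\begin{equation}\label{eq:gen}
\E\prod_{\sigma\in T}w_\sigma=\det M(w),\qquad M(w)\triangleq I+\frac1n\sum_\sigma (w_\sigma-1)\,\ds\,\ds^\top\succeq0 .
\end{equation}
Equivalently, $T$ is a determinantal process with kernel $\langle\ds,\ds'\rangle/n$ \cite{Lyons}. By Hadamard's inequality, every fixed family $K$ obeys
\begin{equation}\label{eq:neg}
\P(K\subseteq T)\le(3/n)^{|K|}.
\end{equation}

\subsection{Moments of random groups}

Let $\Pc$ be a finite set of primes. A \emph{$\Pc$-group} is a finite abelian group whose order has all its prime factors in $\Pc$. Write $\Sur(\Gamma,G)$ for the set of surjective homomorphisms from $\Gamma$ to $G$.

\begin{lemma}[{\cite[Section 3]{Wood}}]\label{lem:wood}
Let $\Gamma_n$ be random $\Pc$-groups such that $\E|\Sur(\Gamma_n,G)|\to1$ for every $\Pc$-group $G$. Then, for every $\Pc$-group $G$,
\[
\P(\Gamma_n\cong G)\to\frac1{|\Aut G|}\prod_{p\in\Pc}\prod_{i\ge1}(1-p^{-i}).
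\]
\end{lemma}

\section{Overview of results}\label{sec:over}

By Lemma \ref{lem:wood}, we have to show that on average about one surjective class satisfies all of $T$. This average is a sum of $q^N$ determinants, and we do not evaluate it directly. In Section \ref{sec:coc} we use upper bounds alone to learn what the cocycles look like. Each one is either balanced, in a strong spectral sense, or has a sparse reduction modulo a prime. At odd primes $T$ has no nonzero sparse class.

In Section \ref{sec:tor} we delete $k$ random triangles. For large $k$, exactly $q^k$ classes satisfy what remains, and almost all of them are balanced. The conditional law of the deleted triangles depends on real cocycles about which we know nothing. Balance makes this irrelevant: a balanced class survives the return of the $k$ triangles with probability close to $q^{-k}$, whatever the real cocycles are. The product $q^k\cdot q^{-k}$ is the required moment.

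\section{Cocycles of random hypertrees}\label{sec:coc}

Throughout this section the group $G$ is fixed and nontrivial.

\subsection{Conditional empirical entropy of a cochain}

Each vertex $w$ offers the prediction $z(a,w)+z(w,b)$ for the symbol $z(a,b)$.

\begin{definition}
The empirical predictor of $z$ at the edge $(a,b)$, and the conditional empirical entropy of $z$, are
\[
\nu_{ab}(x)=\frac{|\{w\in[n]: z(a,w)+z(w,b)=x\}|}{n},\qquad \hat H(z)=-\sum_{e\in E}\log\nu_e(z(e)).
\]
\end{definition}

\begin{lemma}\label{lem:had}
For $\theta\in[0,1]$, $\E\theta^{V(z)}\le\prod_{e}(\nu_e(z(e))+\theta)$. In particular, $\P(V(z)=0)\le e^{-\hat H(z)}$.
\end{lemma}
\begin{proof}
In \eqref{eq:gen}, give weight $1$ to the satisfied triangles and $\theta$ to the others. If $e$ lies in $m_e$ violated triangles, then $\nu_e(z(e))=1-m_e/n$, so
\begin{equation}\label{eq:diag}
M_{ee}=1-(1-\theta)m_e/n\le\nu_e(z(e))+\theta .
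\end{equation}
Now apply Hadamard's inequality.
\end{proof}

For a character $\chi$ of $G$, let $A_\chi$ be the $n\times n$ Hermitian matrix with entries $\chi(z(a,b))$. Combining Lemma \ref{lem:had} with a two-part code gives the first structural result.

\begin{theorem}\label{thm:code}
Fix $\e>0$. W.h.p., the following holds for every cochain $z$ with $V(z)\le\sqrt n$ and every character $\chi$. Either $\|A_\chi\|\le\e n$, or $\chi(z(\ds))=1$ for all but $\e\binom n3$ triangles $\sigma$.
\end{theorem}

\subsection{Balanced cochains}

Theorem \ref{thm:code} describes most edges. Resampling requires a statement about all of them. Put
\[
L(z)=\frac1n\sum_{\sigma\text{ satisfied by }z}\ds\,\ds^\top .
\]

\begin{definition}
A cochain $z$ is
\begin{itemize}
\item \emph{$\e$-sparse} if it violates at most $\e\binom n3$ of all triangles;
\item \emph{$\e$-uniform} if $\|A_\chi\|\le\e n$ for all $\chi\ne1$;
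\item \emph{$\e$-balanced} if $\|qL(z)-Q\|\le\e$.
\end{itemize}
Each property depends only on the class of $z$.
\end{definition}

\begin{theorem}\label{thm:bal}
For every $\e>0$ there is $\e_1>0$ such that, w.h.p., every $\e_1$-uniform cochain with $V(z)\le\sqrt n$ is $\e$-balanced.
\end{theorem}

\begin{corollary}\label{cor:dich}
Fix $\e>0$. W.h.p., every cochain $z$ with $V(z)\le\sqrt n$ either is $\e$-balanced, or has $\psi\circ z$ $\e$-sparse for some prime $p$ and some nonzero homomorphism $\psi:G\to\F_p$.
\end{corollary}
\begin{proof}
Take $\e_1\le\e$ from Theorem \ref{thm:bal}. If $z$ is not $\e_1$-uniform, Theorem \ref{thm:code} gives $\chi\neq1$ with $\chi(z(\ds))=1$ on all but $\e_1\binom n3$ triangles. The same holds for a power of $\chi$ that has prime order $p$, and such a character equals $e^{2\pi i\psi/p}$ for some $\psi\ne0$.
\end{proof}

\subsection{Sparse cochains and small cycles}

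The next theorem handles the second alternative. It is the only place where the prime $2$ behaves differently.

\begin{theorem}\label{thm:sparse}
There are $\e_0>0$ and $C$, depending only on $G$, such that the following hold.
\begin{enumerate}
\item[(i)] For each fixed $\kappa\ge0$ and all large $n$,
\[
\sum_{\e_0\text{-sparse classes }z}\E\,(\kappa/N)^{V(z)}\le Ce^{(q-1)\kappa/3},
\]
where $0^0=1$.
\item[(ii)] W.h.p., every $\e_0$-sparse class in $H^1(T;G)$ has a representative $z$ with $2z=0$ that is supported on at most $\log^3n$ edges.
\end{enumerate}
\end{theorem}

We also need a dual fact, which is proved in the Appendix.

\begin{lemma}\label{lem:cyc}
There is $\delta>0$ such that, w.h.p., every nonempty $K\subseteq T$ in which no edge lies in exactly one triangle has $|K|\ge\delta n^2$. In particular, this holds for the support of every $\F_p$-cycle of $T$.
\end{lemma}

\section{Distribution of the torsion}\label{sec:tor}

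From now on, \emph{sparse} means $\e_0$-sparse. Here $\e_0\le1/10$ is small enough for Theorem \ref{thm:sparse} to hold for $\Z/4$ and for the finitely many groups $\F_p$ under consideration.

\subsection{Resampling}

List the triangles of $T$ in uniformly random order as $\sigma_1,\sigma_2,\ldots$, and let $F_k=T\setminus\{\sigma_1,\ldots,\sigma_k\}$. The space
\[
\Hc=\{h\in\Zc:\langle h,\ds\rangle=0\text{ for all }\sigma\in F_k\}
\]
has dimension $k$.

\begin{lemma}\label{lem:res}
Let $z\in H^1(F_k;G)$ be chosen as a function of $F_k$, and let $L_\Hc$ be the compression of $L(z)$ to $\Hc$. Then
\[
\P(V(z)=0\mid F_k)=\det L_\Hc,\qquad \P(z\text{ satisfies }\sigma_k\mid F_k)=\tfrac1k\tr L_\Hc .
\]
If $z$ is $\e$-balanced, all eigenvalues of $L_\Hc$ lie between $(1-\e)/q$ and $(1+\e)/q$.
\end{lemma}
\begin{proof}
Let $u_\sigma$ be the projection of $\ds/\sqrt n$ onto $\Hc$. By \eqref{eq:lap}, $\sum_\sigma u_\sigma u_\sigma^\top$ is the identity on $\Hc$. For a $k$-set $K$, the determinant of the boundaries of $F_k\cup K$ is $\det(u_\sigma)_{\sigma\in K}$ times a factor that depends only on $F_k$. Hence
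\[
\P(T\setminus F_k=K\mid F_k)=\big(\det(u_\sigma)_{\sigma\in K}\big)^2 .
\]
The first formula is now Cauchy--Binet. For the second, each $\sigma$ belongs to $T\setminus F_k$ with conditional probability $\|u_\sigma\|^2$, and $\sigma_k$ is a uniform element of that set. The last claim holds because $\Hc\subseteq\Zc$.
\end{proof}

Let $S_p(F)$ be the set of sparse classes in $H^1(F;\F_p)$. The next theorem says that a few deletions remove all $p$-torsion and create many classes that are not sparse.

\begin{theorem}\label{thm:del}
Fix a prime $p$ and an integer $s$. Let $\Ec_{k}$ be the event that $F_k$ has no $\F_p$-cycle and that $S_p(F_k)$ is a subspace of codimension at least $s$ in $H^1(F_k;\F_p)$. Then
\[
\lim_{k\to\infty}\liminf_{n\to\infty}\P(\Ec_{k})=1 .
\]
\end{theorem}

\subsection{The limit law}

\begin{theorem}\label{thm:main}
Let $\Pc$ be a finite set of odd primes, and for each $p\in\Pc$ let $G_p$ be a finite abelian $p$-group. Then
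\[
\lim_{n\to\infty}\P\big(\Gamma_{n,p}\cong G_p\text{ for all }p\in\Pc\big)=\prod_{p\in\Pc}\frac{1}{|\Aut G_p|}\prod_{i\ge1}(1-p^{-i}).
\]
\end{theorem}

\begin{theorem}\label{thm:two}
The Sylow $2$-subgroup is tight:
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\P(|\Gamma_{n,2}|>K)=0 .
\]
\end{theorem}

\begin{remark}
Together with \cite{M2}, Theorem \ref{thm:main} shows that \eqref{eq:conj} holds if and only if $p$ is odd. For example, the probability that $3$ divides $|H_1(T_n)|$ tends to $1-\prod_i(1-3^{-i})\approx0.44$.
\end{remark}

\section{Proofs}\label{sec:proofs}

Two known results on quadratic forms are used in the proof of Theorem \ref{thm:bal}. The first is the moment generating function form of the Hanson--Wright inequality. Its decoupling proof \cite{RV} applies equally to complex coordinates.

\begin{lemma}\label{lem:hw}
There are absolute constants $c,C>0$ with the following property. If $x$ has independent centered complex coordinates of modulus one, and $H$ is Hermitian with $\|H\|\le c$, then $\E\exp(x^*Hx-\tr H)\le\exp(C\|H\|_F^2)$.
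\end{lemma}

\begin{lemma}[de Jong \cite{dJ}]\label{lem:dj}
Consider a sequence of sums $S=\sum_{a<b}f_{ab}(y_a,y_b)$, where the $y_a$ are independent and each term has conditional mean zero given either argument. If $\max_a\sum_b\Var f_{ab}/\Var S\to0$ and $\E S^4/(\Var S)^2\to3$, then $S/\sqrt{\Var S}$ converges in law to a standard normal variable.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:code}}

Fix $\gamma\in(0,1)$. Call $z$ \emph{consistent} if
\[
|f^*(A_\chi-A_\chi^2/n)f|\le\gamma n^2
\]
for all $\chi$ and all $f\in\mathbb{C}^n$ with $\|f\|_\infty\le1$. Since $(A_\chi^2)_{ab}/n=\sum_x\chi(x)\nu_{ab}(x)$, this says that $z$ agrees on average with its predictor. We first show that w.h.p.\ every $z$ with $V(z)\le\sqrt n$ is consistent.

Let $\eta=\gamma^2/(200q)$ and $\ell=\lceil\log^2n\rceil$. For a list $W$ of $\ell$ vertices, define $\nu_e^W$ like $\nu_e$, with $w$ running over $W$ only. By Hoeffding's inequality for a random list, when $n$ is large every $z$ has a list with $|\nu^W_e(x)-\nu_e(x)|\le\eta$ for all $e$ and $x$. Fix one such list for each $z$. The \emph{context} of $z$ consists of $W$ and the values of $z$ on the edges that meet $W$. There are at most $n^\ell q^{n\ell}=e^{o(n^2)}$ contexts.

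A context determines the probability distributions
\[
\mu_e=\frac{\nu_e^W+2\eta}{1+2q\eta},\qquad e\in E .
\]
For $z$ with this context, $\nu_e+\eta\le(1+2q\eta)\mu_e$ and $\|\mu_e-\nu_e\|_1\le5q\eta\le\gamma/2$. Lemma \ref{lem:had} with $\theta=\eta$ gives
\begin{equation}\label{eq:kraft}
\P(V(z)\le\sqrt n)\le\eta^{-\sqrt n}e^{q\eta n^2}\prod_e\mu_e(z(e)).
\end{equation}

Let $\bar A_\chi$ be the mean of $A_\chi$ under the product measure $\prod_e\mu_e$. If $z$ has the given context and is inconsistent, then $|f^*(A_\chi-\bar A_\chi)f|\ge\gamma n^2/2$ for some $\chi$ and $f$. After rounding the coordinates of $f$, the same holds with $\gamma n^2/4$ for an $f$ in a fixed set of size $e^{O(n)}$. For each such $f$ and $\chi$, Hoeffding's inequality bounds the product measure of this event by $2e^{-\gamma^2n^2/64}$. Therefore the sum of \eqref{eq:kraft} over all inconsistent $z$ is at most
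\[
\exp\big(o(n^2)+\gamma^2n^2/200-\gamma^2n^2/64\big)\to0 .
\]

Now let $z$ be consistent, and let $\lambda_in$ be the eigenvalues of $A_\chi$. Then $\sum_i\lambda_i^2=1$. Suppose that one of them, $\lambda n$, has $|\lambda|>\e$, and let $v$ be a unit eigenvector. Each row of $A_\chi$ has norm $\sqrt n$, so $f=|\lambda|\sqrt n\,v$ has $\|f\|_\infty\le1$. Consistency gives $|\lambda|^3(1-\lambda)\le\gamma$, hence $\lambda\ge1-\gamma/\e^3$. For small $\gamma$ it follows that
\[
\frac1{n^3}\sum_{a,b,c}\chi\big(z(a,b)+z(b,c)+z(c,a)\big)=\sum_i\lambda_i^3\ge\lambda^3-(1-\lambda^2)\ge1-\frac{5\gamma}{\e^3}.
\]
Every term on the left that differs from $1$ has real part at most $\cos(2\pi/q)$. Taking $\gamma$ small in terms of $\e$ and $q$ completes the proof.

\subsection{Proof of Theorem \ref{thm:bal}}

Implied constants depend only on $q$, and we assume $n\ge1/\e_1$. An imbalance at one edge has probability only $e^{-\Theta(n)}$, so we must count uniform cochains to within a factor $e^{\eta n}$ with $\eta$ small.

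\emph{Step 1: the determinant.} Put
\[
\phi_\sigma=q\,\mathbf 1\{z(\ds)=0\}-1=\sum_{\chi\ne1}\chi(z(\ds)),
\]
and note that $\phi_\sigma^2=(q-1)+(q-2)\phi_\sigma$. Write
\[
X=qL(z)-Q=\frac1n\sum_\sigma\phi_\sigma\,\ds\,\ds^\top=D+Y,
\]
where $D$ is the diagonal part, with entries $D_e=\frac1n\sum_{\sigma\supset e}\phi_\sigma$.

Let $z$ be $\e_1$-uniform. Since $nD_{ab}=\sum_{\chi\ne1}\big((A_\chi)_{ba}(A_\chi^2)_{ab}-2\big)$ and $\|A_\chi^2\|_F\le\e_1n^2$,
\begin{equation}\label{eq:D}
\sum_eD_e^2=O(\e_1^2n^2),\qquad\sum_e|D_e|=O(\e_1n^2).
\end{equation}
Next, $h^\top Yh=-\frac1n\sum_vh_v^\top\Phi_vh_v$. Here $h_v=(h(v,a))_{a\ne v}$, and $\Phi_v$ has zero diagonal and entries $\phi_{vab}$. The matrix $\Phi_v$ is a sum over $\chi\ne1$ of principal submatrices of $A_\chi-I$, each conjugated by a diagonal unitary matrix. As $\sum_v\|h_v\|^2=2\|h\|^2$, we get $\|Y\|=O(\e_1)$. Using \eqref{eq:D} and $(Y^2)_{ee}=O(1/n)$,
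\[
\tr Y^2=\frac6{n^2}\sum_\sigma\phi_\sigma^2=(q-1)n+O(\e_1n),\qquad \tr(DY^2)=O(\e_1n),\qquad\tr Y^3=O(\e_1n).
\]

Let $g(x)=x-x^2/2+x^3/3$, so that $\log(1+x)\le g(x)$ for $x\ge-1$. Apply \eqref{eq:gen} with weight $q$ on satisfied triangles and $q\theta$ on the others, where $\theta=n^{-3}$. The resulting matrix differs from $I+X$ by at most $q\theta$ in norm, and $\|X\|\le q$. Hence $q^N\E\theta^{V(z)}\le\exp(\tr g(X)+o(1))$. Since
\[
\tr g(X)=\sum_eg(D_e)-\tfrac12\tr Y^2+\tr(DY^2)+\tfrac13\tr Y^3,
\]
we obtain, for large $n$,
\begin{equation}\label{eq:oneloop}
\P(V(z)\le\sqrt n)\le q^{-N}\exp\Big(\sum_eg(D_e)-\frac{(q-1)n}{2}+O(\e_1n)\Big).
\end{equation}

\emph{Step 2: exposing one vertex.} Let $z$ now be a uniformly random cochain. Let $\Psi_j$ be the sum $\sum_{e\subset[j]}g(D_e)$, where $D_e$ is computed from the triangles inside $[j]$ only, still with the factor $1/n$. Let $\mathcal U_j$ be the event that the $[j]\times[j]$ submatrix of $A_\chi$ has norm at most $\e_1n$ for all $\chi\ne1$. These events decrease in $j$. Put $\Delta=\Psi_{j+1}-\Psi_j$ and $v_j=(q-1)j^2/(2n^2)$.

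We claim that for every $\eta>0$, if $\e_1$ is small and $n$ is large, then for all $j<n$ and all values of $z$ on $[j]$ that lie in $\mathcal U_j$, the conditional expectations obey
\begin{equation}\label{eq:step}
\E e^{\Delta}\le e^{3v_j+\eta},\qquad\E e^{2\Delta}=O(1).
\end{equation}

In proving this, $A_\chi$ and $D_e$ refer to $[j]$, and \eqref{eq:D} still holds. The variables $y_a=z(j+1,a)$ are independent and uniform. For distinct $a,b\le j$ set
\[
\xi_{ab}=\sum_{\chi\ne1}\chi(y_a)(A_\chi)_{ab}\overline{\chi(y_b)},\qquad R_a=\frac1n\sum_{b\ne a}\xi_{ab},
\]
\[
S=\frac1n\sum_e\xi_e,\qquad S'=\frac1n\sum_e(D_e^2-D_e)\xi_e .
\]
Adding the vertex $j+1$ changes $D_e$ by $\xi_e/n$ and creates new entries $R_a$, with $\sum_aR_a=2S$. Expanding $g$ and using \eqref{eq:D} gives
\begin{equation}\label{eq:Delta}
\Delta=3S-\frac1{2n^2}\sum_e\xi_e^2-\frac12\sum_aR_a^2+S'+\frac13\sum_aR_a^3+O(\e_1).
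\end{equation}

Let $x_\chi=(\overline{\chi(y_a)})_a$. We have $|R_a|\le q$ and
\[
\sum_aR_a^2\le\frac q{n^2}\sum_{\chi\ne1}\|(A_\chi-I)x_\chi\|^2 .
\]
This upper bound, $S$ and $S'$ are sums of Hermitian forms in the vectors $x_\chi$. Each form has operator norm $O(\e_1)$, and Frobenius norm and trace $O(1)$. Lemma \ref{lem:hw} and H\"older's inequality give the second bound in \eqref{eq:step}.

In particular $e^\Delta$ is uniformly integrable. For the first bound it therefore suffices to find the limit law of $\Delta$ along any sequence of instances with $\e_1\to0$ and $v_j\to v$. The $\xi_{ab}$ are bounded, have variance $q-1$, and have conditional mean zero given either $y_a$ or $y_b$. Thus $\Var S\to v$ and $\E S'^2=O(\e_1^2)$. Also
\[
n^{-2}\sum_e\xi_e^2=v_j+(q-2)S/n+O(1/n)\to v
\]
in probability. Given $y_a$, the terms of $R_a$ are independent, so $\E\sum_a|R_a|^3=O(n^{-1/2})$.

A product of four of the $\xi$'s has mean zero unless each of its vertices occurs in at least two factors. There are $O(n^3)$ products on at most three vertices. The remaining ones are pairs of disjoint doubled edges and $4$-cycles. The sum of the means over ordered $4$-cycles is
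\[
\sum_{\chi\ne1}\tr A_\chi^4+O(n^3)=o(n^4).
\]
It follows that $\E S^4=3(\Var S)^2+o(1)$. By Lemma \ref{lem:dj}, $S$ converges in law to $\mathcal N(0,v)$; for $v=0$ this is immediate. The same count shows that $n^{-2}\sum_a\sum_{b\ne b'}\xi_{ab}\xi_{ab'}$ has second moment $o(1)$. Hence $\sum_aR_a^2\to2v$ in probability.

By \eqref{eq:Delta}, $\Delta$ converges in law to $\mathcal N(-3v/2,9v)$. So $\E e^\Delta\to e^{3v}$, and \eqref{eq:step} is proved.

\emph{Step 3: the union bound.} For small $\e_1$ we have $\|Y\|\le\e/2$. An $\e_1$-uniform cochain that is not $\e$-balanced then has $|D_e|>\e/2$ for some $e$. By symmetry, at the cost of a factor $n^2$, we may take $e=\{n-1,n\}$. This entry is $R_{n-1}$ in the last exposure step. By Hoeffding's inequality, it exceeds $\e/2$ in modulus with conditional probability at most $2e^{-\e^2n/(2q^2)}$.

Use the Cauchy--Schwarz inequality and the second bound of \eqref{eq:step} in the last step, and the first bound in all earlier steps. Since $\sum_{j<n}3v_j\le(q-1)n/2$,
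\[
\E\big[e^{\Psi_n};\ \mathcal U_n,\ |D_{\{n-1,n\}}|>\e/2\big]\le O(1)\exp\Big(\frac{(q-1)n}2+\eta n-\frac{\e^2n}{4q^2}\Big).
\]
There are $q^N$ classes. By \eqref{eq:oneloop}, the expected number of classes that are $\e_1$-uniform, are not $\e$-balanced and have $V(z)\le\sqrt n$ is at most
\[
O(n^2)\exp\big(O(\e_1n)+\eta n-\e^2n/(4q^2)\big).
\]
This tends to zero if first $\eta$ and then $\e_1$ are chosen small enough.

\subsection{Proof of Theorem \ref{thm:sparse}}

Let $\theta=\kappa/N$. Let $\eta>0$ be small in terms of $q$, and set
\[
\zeta=\eta/(100q),\qquad\beta=\zeta^2/2,\qquad\e_0=\beta\eta/2 .
\]
In each sparse class choose a representative $z$ whose support graph $U$ has the fewest edges. Some vertex lies in at most $\e_0N$ violated triangles. Normalizing $z$ to vanish on the edges at that vertex shows that $|U|\le\e_0n^2$.

Call a vertex \emph{heavy} if its degree in $U$ exceeds $\eta n$, and \emph{light} otherwise. The set $B$ of heavy vertices has $|B|\le\beta n$. An edge is light if both its endpoints are. Let $U'$ be the set of light edges of $U$, and let $u=|U'|$. Then $|U|\le u+n|B|$.

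Let $b$ be the number of pairs $(a,xy)$ with $a\in B$, $xy$ a light edge, and $z(a,x)\ne z(a,y)$. By minimality, $z(a,\cdot)$ takes no value more often than $0$ on $[n]\setminus\{a\}$. So for heavy $a$, every value is avoided by at least $\eta n$ vertices, and
\begin{equation}\label{eq:b}
b\ge\eta|B|n^2/4 .
\end{equation}

\emph{Step 1: splitting the determinant.} Let $M=M(w)$, with weight $1$ on satisfied triangles and $\theta$ on the others. Then $\E\theta^{V(z)}=\det M$. Let $\Pi$ be the projection onto the coordinates outside $U'$, and put
\[
M'=\frac1n\sum_\sigma w_\sigma\,\ds\,\ds^\top+\frac1n\Pi\nabla\nabla^\top\Pi .
\]
If $M_0$ denotes the first summand, then $M'$ is the Gram matrix of the map
\[
h\mapsto\big(M_0^{1/2}h,\ \nabla^\top\Pi h/\sqrt n\big)
\]
from $\Zc\oplus\Zc^\perp$ to $\Zc\oplus\mathbf 1^\perp$. This map is block triangular, and $\nabla/\sqrt n$ maps $\mathbf 1^\perp$ isometrically onto $\Zc^\perp$. Hence
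\[
\det M'=\det M\cdot\prod_i(1-\lambda_i/n)^2,
\]
where the $\lambda_i$ are the Laplacian eigenvalues of the graph $U'$. They are at most $2\eta n$ and sum to $2u$, so the product is at least $e^{-5u/n}$. The diagonals of $M$ and $M'$ agree outside $U'$. Fischer's inequality gives
\begin{equation}\label{eq:split}
\E\theta^{V(z)}\le e^{5u/n}\,\det\big(L(z)[U',U']+\theta I\big)\prod_{e\notin U'}M_{ee}.
\end{equation}

Consider first the light edges outside $U$. For each $xy\in U'$, at least $(1-3\eta)n$ light vertices $w$ are adjacent in $U$ to neither $x$ nor $y$. Each triangle $xyw$ is violated and contains two light edges outside $U$. In addition, at least $b-|B|u$ violated triangles consist of a heavy vertex and a light edge outside $U$. By \eqref{eq:diag}, the product of $M_{ee}$ over these edges is at most
\[
\exp\big(-(1-\theta)[(2-6\eta-\beta)u+b/n]\big).
\]

Next consider an edge $ax$ with $a\in B$; if both endpoints are heavy, let $a$ be the smaller. Let $\pi_a$ be the empirical distribution of $(z(a,w))_{w\in[n]}$, and let $d_x$ be the degree of $x$ in $U$. A vertex $w$ predicts $z(a,x)$ correctly only if $z(a,w)=z(a,x)$ or $wx\in U$. So, for large $n$,
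\[
M_{ax,ax}\le\theta+\pi_a(z(a,x))+\frac{d_x}n\le\big(\pi_a(z(a,x))+2\zeta\big)\Big(1+\frac{d_x}{\zeta n}\Big).
\]
The second factors multiply to at most $\exp(2\beta|U|/\zeta)=e^{\zeta|U|}$. Let $\rho(z)$ be the product of the first factors. Then \eqref{eq:split} yields
\begin{equation}\label{eq:split2}
\E\theta^{V(z)}\le\rho(z)\,e^{\zeta n|B|-0.9b/n}\;e^{-1.9u}\det\big(L(z)[U',U']+\theta I\big).
\end{equation}

Both $\rho(z)$ and $b$ depend only on the \emph{heavy data}, which consist of $B$ and the values of $z$ on the edges meeting $B$. We code these data by giving $B$, then the distributions $\pi_a$, and then the values. For each $m$ this gives
\begin{equation}\label{eq:heavy}
\sum_{\text{heavy data with }|B|=m}\rho\le n^m(n+1)^{qm}(1+2q\zeta)^{nm}\le e^{3q\zeta nm}.
\end{equation}

\emph{Step 2: clusters.} Fix the heavy data, and expand the determinant in \eqref{eq:split2} by Cauchy--Binet. A term is a set of $u$ \emph{rows}. A row is either a satisfied triangle, with vector $\ds|_{U'}$ and weight $1/n$, or the unit vector of an edge of $U'$, with weight $\theta$. The value of the term is the product of the weights times the squared determinant of the vectors.

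A row \emph{touches} the edges on which its vector is nonzero. Call it an \emph{anchor} if it touches exactly one edge. An anchor is either a unit vector or a triangle with a heavy vertex.

A nonzero term splits into connected components, which we call \emph{clusters}. A cluster consists of $j$ light edges with nonzero labels and maximum degree at most $\eta n$, together with $j$ rows that connect them and have nonzero determinant. Give it the weight
\[
e^{-1.9j}\times(\text{product of row weights})\times(\text{determinant})^2 .
\]
Let $W$ be the total weight of all possible clusters. The family of clusters determines both the term and the values of $z$ on light edges. Therefore
\begin{equation}\label{eq:W}
\sum_{z\text{ with the given heavy data}}e^{-1.9u}\det\big(L(z)[U',U']+\theta I\big)\le e^W .
\end{equation}

To bound $W$, explore a cluster from a labelled root edge. If the cluster has an anchor, we choose one in advance, start from its edge, and do not list it again. Process the discovered edges one at a time, and at each list the unlisted rows that touch it. Distinct triangles on an edge have distinct apexes and no other side in common. The possible rows at an edge are of three kinds.
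\begin{enumerate}
\item[(a)] A triangle touching exactly one other edge, which is new. The new label is forced. There are at most $2n$ choices, of total weight at most $2$.
\item[(b)] A triangle touching two new edges. There are at most $qn$ choices of apex and labels, of total weight at most $q$.
\item[(c)] An anchor, or a triangle touching another edge that is already discovered. At most one new edge appears, and its label is forced. The total weight is at most $\beta+\theta+2\eta\le3\eta$.
\end{enumerate}

Suppose that $r$ rows of kind (c) are listed and that $t$ rows touch three edges. Rows and edges are equal in number. So the number of listed rows that bring no new edge equals the number of rows of kind (b), plus one if there is no anchor. Hence there are at most $r$ rows of kind (b), and $t\le r$. Without an anchor, $t\le r-1$.

A connected square matrix with entries $0,\pm1$ and at most two nonzero entries per row has determinant at most $2$ in modulus. The bound is $1$ if some row has a single nonzero entry. Split each three-edge row into a two-edge row plus a one-edge row. This writes the determinant of the cluster as a sum of $2^t$ determinants, each with at most $2t+1$ components. So its square is at most $4\cdot64^t$, and it is $1$ if $t=0$ and there is an anchor. In every case the square is at most $256^r$.

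We therefore obtain an upper bound if we drop the determinant, multiply the weights of kind (b) by $\sqrt\eta$, and multiply those of kind (c) by $256/\sqrt\eta$. Also write $e^{-1.9j}\le0.95^jx^j$ with $x=0.16$, and set the factor $0.95^j$ aside. For $\tau=0.3$ and small $\eta$,
\begin{equation}\label{eq:tau}
x\exp\big(2\tau+q\sqrt\eta+768\sqrt\eta\big)<\tau ,
\end{equation}
because $0.16e^{0.6}<0.292$. Charge the factor $x$ to each edge when it is processed. By \eqref{eq:tau} and induction on the number of remaining steps, the finite continuations of a state with $i$ unprocessed edges have total modified weight at most $\tau^i$. In particular, each root contributes at most $\tau$.

There are $b$ choices for a triangle anchor with its labelled edge, and at most $(q-1)\binom n2$ choices for a unit vector with its labelled edge. So clusters with an anchor have total weight at most
\begin{equation}\label{eq:anch}
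0.3\big(b/n+(q-1)\kappa\big)+o(1).
\end{equation}

\emph{Step 3: clusters without anchors.} Let such a cluster have $j$ edges on $v$ vertices. Its graph is connected. We claim that $j\ge v$, and that $j=v$ forces $2z=0$ on the cluster.

A two-edge row touching $xy$ and $xw$ means that $z(x,y)=z(x,w)$. It imposes the equation $h(x,y)=h(x,w)$ on a real vector $h$. Call two edges \emph{linked} if a chain of two-edge rows joins them. If a set of edges connected by such rows forms a tree, orient it from one side of its bipartition to the other. Then $z$ is constant on the set, and $h=1$ solves its two-edge equations.

Assume $j\le v$, so the graph has at most one cycle. Suppose there is a three-edge row $xyw$, which is then that cycle. A shortest chain linking two of its sides would form a tree and give, say, $z(x,y)=z(x,w)$. This would force $z(y,w)=0$, which is false. So the three sides lie in different linked classes, each of them a tree. The two-edge equations then have three independent real solutions, and one further row cannot make the determinant nonzero.

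Hence all rows touch two edges, and all edges are linked. The graph is not a tree, since the determinant is nonzero, so $j=v$. All labels equal $\pm g$ for a single $g\in G$. If $2g\ne0$, then $h=\pm1$ according as $z=\pm g$ is a real solution, which is again impossible. This proves the claim.

There are at most $qn^2$ roots, so clusters with $j>\log^2n$ have total weight at most $qn^2\,0.95^{\log^2n}=o(1)$. Now fix $j\le\log^2n$. Exactly $j-v+2$ rows have an apex that was seen earlier. At each step, the choices with such an apex have total modified weight $O(j/n)$. Because \eqref{eq:tau} is strict, we may multiply their weights by $cn/j$, for a small constant $c$, and keep the bound $\tau$. So clusters with $j$ edges and $j-v+2\ge i$ have total weight at most
\[
qn^2\,0.95^j\,(j/cn)^i .
\]
Sum over $j$. Taking $i=2$ shows that all clusters without anchors have total weight at most a constant $C_0$. Taking $i=3$ shows that those with $2z\ne0$ have total weight $o(1)$.

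\emph{Step 4: summation.} By \eqref{eq:anch} and Step 3,
\[
W\le0.3\,b/n+0.3(q-1)\kappa+C_0+o(1).
\]
Combine this with \eqref{eq:b}, \eqref{eq:split2}, \eqref{eq:heavy} and \eqref{eq:W}. For fixed $\kappa$, the classes with $B\ne\emptyset$ contribute at most
\[
O(1)\sum_{m\ge1}\exp\big((3q+1)\zeta nm-0.15\,\eta nm\big)=o(1).
\]
Those with $B=\emptyset$ contribute at most $\exp(0.3(q-1)\kappa+C_0+o(1))$. This proves (i).

For (ii), take $\kappa=0$. It remains to consider $B=\emptyset$, where there are no anchors. Families containing a cluster with $2z\ne0$, or with more than $\log^2n$ edges, contribute $o(1)e^{C_0}$. Families of more than $\log n$ clusters contribute at most $\sum_{m>\log n}C_0^m/m!=o(1)$. So the expected number of classes that contradict (ii) tends to zero.

\subsection{Proof of Theorem \ref{thm:del}}

Fix $k$. Every class in $H^1(F_k;\F_p)$ has $V(z)\le k$. By Corollary \ref{cor:dich}, w.h.p.\ each of them is sparse or $\e_0$-balanced. Taking the trace of $L(z)$ shows that an $\e_0$-balanced class satisfies at most a fraction $(1+\e_0)/p\le0.55$ of all triangles. A sum of two sparse classes satisfies at least a fraction $0.8$, so it must be sparse. Thus $S_p(F_k)$ is w.h.p.\ a subspace.

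On this event, let $\mathcal C\subseteq\F_p^k$ be its image under $z\mapsto(z(\ds_i))_{i\le k}$, and let $r=k-\dim\mathcal C$. The kernel of this map is $S_p(T)$, and $V(z)$ is the Hamming weight of the image of $z$. Put $\lambda=1/(p-1)$. The MacWilliams identity gives
\[
\sum_{z\in S_p(F_k)}\lambda^{V(z)}\ge\sum_{c\in\mathcal C}\lambda^{\mathrm{wt}(c)}
=p^{-r}\sum_{c\in\mathcal C^\perp}2^{k-\mathrm{wt}(c)}(1-\lambda)^{\mathrm{wt}(c)}\ge p^{-r}2^k .
\]
Given $T$, any $j$ of its triangles are all deleted with probability at most $(k/N)^j$. By Theorem \ref{thm:sparse}(i) with $\kappa=\lambda k$, the left side has mean at most $Ce^{k/3}$. So for every $r_0$,
\[
\limsup_{n\to\infty}\P(r\le r_0)\le Cp^{r_0}(e^{1/3}/2)^k,
\]
which tends to zero as $k\to\infty$. Since $\dim H^1(F_k;\F_p)\ge k$, the codimension of $S_p(F_k)$ is at least $r-\dim S_p(T)$. Theorem \ref{thm:sparse}(i) with $\kappa=0$ gives $\E|S_p(T)|\le C$. This proves the assertion about the codimension, for every $s$.

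We turn to cycles. Fix $t$, and let $\mathcal B$ be the event that $H^1(F_{k+1};\F_p^t)$ contains an $\e_0$-balanced class. This event depends only on $F_{k+1}$. If $S_p(F_{k+1})$ has codimension at least $t$, take $t$ classes that are independent modulo it. They form an $\F_p^t$-valued class with no sparse image in $\F_p$, and Corollary \ref{cor:dich} applies. Hence $\lim_k\liminf_n\P(\mathcal B)=1$.

Let $\mathcal A$ be the event that $\sigma_{k+1}$ lies in the support of an $\F_p$-cycle of $F_k$. On $\mathcal A$, every class in $H^1(F_{k+1};\F_p^t)$ satisfies $\sigma_{k+1}$. So Lemma \ref{lem:res} gives
\[
\P(\mathcal A)\le2p^{-t}+\P(\mathcal B^c).
\]
On the other hand, $\sigma_{k+1}$ is uniform in $F_k$. By Lemma \ref{lem:cyc},
\[
\P(\mathcal A)\ge\delta\,\P(F_k\text{ has an }\F_p\text{-cycle})-o(1).
\]
Let $n$, then $k$, and then $t$ tend to infinity.

\subsection{Proof of Theorem \ref{thm:main}}

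Let $\mathcal D$ be the event that $S_p(T)=\{0\}$ for all $p\in\Pc$. These primes are odd, so Theorem \ref{thm:sparse}(ii) gives $\P(\mathcal D)\to1$.

For a $\Pc$-group $G$, call $z\in H^1(F_k;G)$ \emph{generic} if $\psi\circ z$ is not sparse for any $p\in\Pc$ and any nonzero $\psi:G\to\F_p$. Let $Z_G$ be the number of generic $z$ with $V(z)=0$. A homomorphism into $G$ is surjective exactly when all these compositions are nonzero. Therefore
\begin{equation}\label{eq:ZG}
Z_G=|\Sur(H_1(T),G)|\quad\text{on }\mathcal D .
\end{equation}

Let $\Ec$ be the event, determined by $F_k$, that the following hold.
\begin{enumerate}
\item For each $p\in\Pc$, $F_k$ has no $\F_p$-cycle, and $S_p(F_k)$ is a subspace of codimension at least $s$.
\item For each $\Pc$-group $G$ with $|G|\le k$, every generic class is $k^{-2}$-balanced.
\end{enumerate}
By Theorem \ref{thm:del} and Corollary \ref{cor:dich}, we can let $k=k_n$ and $s=s_n$ tend to infinity so slowly that $\P(\Ec)\to1$ and $k^k\P(\mathcal D^c)\to0$.

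Fix $G$, of order $q$. On $\Ec$, the group $H_1(F_k)$ is the direct sum of $\Z^k$ and a finite group of order prime to $q$. So $H^1(F_k;G)\cong G^k$, and $Z_G\le q^k\le k^k$ for large $n$. If $z$ is uniform in $H^1(F_k;G)$, then $\psi\circ z$ is uniform in $H^1(F_k;\F_p)$, and it is sparse with probability at most $p^{-s}$. Hence there are $(1-o(1))q^k$ generic classes. By Lemma \ref{lem:res}, each of them has $V(z)=0$ with conditional probability $(1+O(1/k))q^{-k}$. Thus
\[
\E[Z_G\mid F_k]=1+o(1)\quad\text{uniformly on }\Ec .
\]
Together with \eqref{eq:ZG} and $k^k\P(\mathcal D^c)\to0$, this gives
\[
\E\big[\,|\Sur(H_1(T),G)|\ \big|\ \Ec\cap\mathcal D\,\big]\to1 .
\]
Apply Lemma \ref{lem:wood} to $\bigoplus_{p\in\Pc}\Gamma_{n,p}$, conditioned on $\Ec\cap\mathcal D$. Since $\P(\Ec\cap\mathcal D)\to1$, the conditioning does not change the limit. Finally, $|\Aut\bigoplus_pG_p|=\prod_p|\Aut G_p|$.

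\subsection{Proof of Theorem \ref{thm:two}}

Fix $m\ge2$. We first show that w.h.p.\ every surjection $z:H_1(T)\to\Z/2^m$ satisfies
\begin{equation}\label{eq:two}
\|L(z)\|\le4\cdot2^{-m}.
\end{equation}
Apply Corollary \ref{cor:dich} with $\e=\e_0/2$ to the groups $\Z/2^m$ and $2\Z/2^m\Z$. If $z$ is $\e$-balanced, \eqref{eq:two} is clear.

Otherwise $z\bmod2$ is sparse. By Theorem \ref{thm:sparse}(ii), we can choose the representative $z$ so that it is odd only on a set $U_0$ of at most $\log^3n$ edges. Let $z'$ equal $z$ off $U_0$ and zero on $U_0$, viewed as a cochain with values in $2\Z/2^m\Z$. A triangle that meets $U_0$ and is satisfied by $z$ contains two edges of $U_0$. There are at most $\log^6n$ such triangles, so
\[
V(z')\le\log^6n,\qquad\|L(z)\|\le\|L(z')\|+3\log^6n/n .
\]
If $z'$ were not $\e$-balanced, then $z'\bmod4$ would be $\e$-sparse, and so $z\bmod4$ would be sparse. Theorem \ref{thm:sparse}(ii) for $\Z/4$ would then make $z\bmod2$ the zero class, contrary to surjectivity. Hence $\|L(z')\|\le(1+\e)2^{1-m}$, and \eqref{eq:two} follows.

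Suppose that $F_k$ has no $\F_2$-cycle. Then $\Gamma_{n,2}$ has at most $k$ generators, and $|H^1(F_k;\Z/2^m)|=2^{mk}$. By Lemma \ref{lem:res}, the conditional mean of the number of classes that obey \eqref{eq:two} and have $V(z)=0$ is at most $2^{mk}(4\cdot2^{-m})^k=4^k$. If $\Gamma_{n,2}$ has exponent at least $2^m$, it has at least $2^{m-1}$ surjections onto $\Z/2^m$. Therefore
\[
\P\big(|\Gamma_{n,2}|>2^{mk}\big)\le\P(F_k\text{ has an }\F_2\text{-cycle})+4^k2^{1-m}+o(1).
\]
By Theorem \ref{thm:del}, the right side is as small as we wish if first $k$ and then $m$ are large.

\section{Conclusions}\label{sec:concl}

We have shown that the homology of the two-dimensional determinantal hypertree follows the Cohen--Lenstra law at all odd primes, independently across any finite set of them, and that its Sylow $2$-subgroup is tight. The proof weighs the code length of a cochain against its probability of passing the measurements. This identifies the possible cocycles, and resampling a few triangles then gives the exact law.

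Three questions are not answered here. The first is the limit law at $2$, where small cocycles occur with positive probability. The second is the case of uniformly random hypertrees, for which \eqref{eq:gen} is not available. The third is the case of dimension three and higher.

\appendices
\section{Small cycles}

We prove Lemma \ref{lem:cyc} by adapting the first-moment argument of \cite{ALLM} to the bound \eqref{eq:neg}. Fix $\eta$ with $e^{20}\eta^{1/4}\le1/2$, and let $\delta=\eta^3/27$. We may assume that $K$ is connected through shared edges. Let it have $m\le\delta n^2$ triangles and $v$ vertices. It has at most $3m/2$ edges.

Call a vertex heavy if it lies in more than $\eta n$ edges of $K$, and call an edge light if neither endpoint is heavy. The set $B$ of heavy vertices has $|B|\le3m/(\eta n)\le\eta n$. For large $n$ there are at most $e^m$ choices of $B$.

Explore $K$ from a root edge. At each discovered edge, list the unlisted triangles on it by their apexes. Call a listed triangle \emph{cheap} if one of the following holds:
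\begin{itemize}
\item both endpoints of the current edge are heavy;
\item the apex is heavy;
\item the apex is joined to a light endpoint of the current edge by an edge already discovered.
\end{itemize}
For each triangle, consider the number of its light edges minus twice the number of light edges it discovers. These numbers have a nonnegative sum, because every edge of $K$ lies in at least two triangles. The number is $-1$ for a triangle that is not cheap, and at most $3$ otherwise. So at least $m/4$ triangles are cheap.

Give each triangle weight $3/n$, multiplied by $1/\eta$ if it is cheap. At an edge with a light endpoint, the possible triangles have total weight at most
\[
3+\frac{3(|B|+2\eta n)}{\eta n}\le12 .
\]
Over all edges inside $B$, they have total weight at most $3|B|^2/\eta\le m$. So, given $B$ and the root, the explorations have total weight at most $e^{18m+m}$. By \eqref{eq:neg}, the expected number of families $K\subseteq T$ of size $m$ is at most
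\[
n^2e^{20m}\eta^{m/4}\le n^22^{-m}.
\]
The sum over $m>\log^2n$ tends to zero.

Now let $m\le\log^2n$, so that $B=\emptyset$. Every vertex of $K$ lies in at least three triangles, hence $m\ge v$. Equality would make every vertex link a $3$-cycle. Then $K$ would contain the boundary of a tetrahedron, which a hypertree cannot. So $m\ge v+1$.

The number of triangles whose apex was seen earlier is $m-v+2\ge3$. It is also at least $m/4$, since cheap triangles are of this kind. Repeat the count above, now multiplying the weights of these triangles by $n/m$. The possible triangles at each edge have total weight at most $9$. So the expected number of families of size $m$ is at most
\[
n^2e^{14m}(m/n)^{\max(3,\,m/4)} .
\]
The sum over $m\le\log^2n$ also tends to zero.

\end{document}
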